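\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\med}{\operatorname{median}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Finiteness of Chain Classes Away from Homoclinic Tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A homoclinic class need not be locally maximal, even for a $C^1$ generic diffeomorphism. We prove that, generically, this does not happen far away from homoclinic tangencies, whatever the dimension of the manifold and the number of central bundles. We then prove Bonatti's finiteness conjecture: among the diffeomorphisms far away from homoclinic tangencies, an open and dense subset has only finitely many chain classes.
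\end{abstract}

\section{Introduction}

A basic feature of hyperbolic dynamics is that the recurrence splits into finitely many indecomposable pieces. Let $M$ be a closed manifold of dimension $d$, and let ${\rm Diff}(M)$ carry the $C^1$ topology. For $f\in{\rm Diff}(M)$ we say that $x$ {\it leads to} $y$ if there are pseudo orbits from $x$ to $y$ with arbitrarily small jumps. The points that lead to themselves form the set ${\rm CR}(f)$. It is partitioned into {\it chain classes} of points leading to each other.

\medskip
{\bf Theorem} (Smale \cite{Sm}). {\it If ${\rm CR}(f)$ is hyperbolic, then $f$ has finitely many chain classes.}
\medskip

Each of these is the {\it homoclinic class} $H(p)$ of a hyperbolic periodic point $p$, that is, the closure of the transverse intersections of the invariant manifolds $W^s(p)$ and $W^u(p)$ of its orbit. A chain class is {\it isolated} if it is open in ${\rm CR}(f)$; it is then locally maximal. It is {\it aperiodic} if it has no periodic point.

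Beyond hyperbolicity, homoclinic classes are not known to be isolated in advance, so a periodic orbit created near a class may fail to belong to it. This was the obstacle in X.~Wen's study of structurally stable homoclinic classes \cite{W}. He proved that they are hyperbolic in codimension one and away from tangencies, and Wang \cite{Wa} removed these assumptions. Both works go around the obstacle. Here we remove it in the following setting.

\begin{Definition}
A diffeomorphism is {\rm far away from tangencies} if it has a neighborhood in which, for every hyperbolic periodic point $q$, all intersections of $W^s(q)$ and $W^u(q)$ are transverse.
\end{Definition}

\begin{Theorem}\label{T1}
Every homoclinic class of a generic diffeomorphism far away from tangencies is isolated.
\end{Theorem}

Bonatti \cite{B} conjectured that such a diffeomorphism has finitely many chain classes; see also \cite[Conjecture 1]{CSY}. On surfaces this follows from Pujals and Sambarino \cite{PS}. In higher dimension, Crovisier, Sambarino and Yang \cite{CSY} showed that the classes are partially hyperbolic. Finiteness was obtained for attractors by Crovisier and Pujals \cite{CP} when heterodimensional cycles are also excluded, and by Crovisier, Potrie and Sambarino \cite{CPS} when the center is one-dimensional. We prove the conjecture.

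\begin{Theorem}\label{T2}
Among the diffeomorphisms far away from tangencies, there is an open and dense subset whose elements have finitely many chain classes.
\end{Theorem}

Recall that a {\it heterodimensional cycle} consists of two hyperbolic periodic orbits of different {\it indices} (stable dimensions), the unstable manifold of each meeting the stable manifold of the other. A generic diffeomorphism with finitely many classes is hyperbolic or is approximated by such cycles \cite{A,GW}. Hence Theorem \ref{T2} also implies the $C^1$ density conjecture of Palis.

The main step is a perturbation along a central line bundle. It weakens the central derivative only at points whose strong unstable leaves reach a prescribed open set, and strengthens it on the remaining recurrence. We use the towers of Bonatti and Crovisier \cite{BC}, Liao's selecting lemma, and Lipschitz extension in the manner of McShane. Proposition \ref{Fit} is a one-dimensional version of the fitted diffeomorphisms of Shub and Smale (see \cite{SS}).

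\section{Homoclinic classes of generic diffeomorphisms}

In this section we reduce Theorem \ref{T1} to a statement on strong unstable leaves. Write $C(p)$ for the chain class of $p$, and $p_g$ for the continuation of $p$. Every class has arbitrarily small {\it filtrating} neighborhoods: fine pseudo orbits that leave them never return.

\begin{Proposition}\label{Gen}
There is a residual set $\mathcal R_0\subset{\rm Diff}(M)$ whose elements $f$ have the following properties.
\begin{enumerate}
\item Every periodic point $p$ is hyperbolic, $C(p)=H(p)$, and $p$ leads exactly to the points of $\overline{W^u(p)}$. An isolated class has a neighborhood containing exactly one class of each $g$ close to $f$ (see \cite{BC}).
\item Let $f$ be far away from tangencies. Each homoclinic class has a dominated splitting $E^s\oplus E_1\oplus\dots\oplus E_k\oplus E^u$, with $E^s$ uniformly contracted, $E^u$ uniformly expanded and $\dim E_j=1$. It contains a periodic point of index at least $\dim E^s+k-1$, and periodic points whose exponent along any given $E_j$ is arbitrarily close to $0$. Each aperiodic class has such a splitting with $k=1$, and all its central exponents vanish (see \cite[Theorem 1.1]{CSY}).
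\end{enumerate}
\end{Proposition}

We also use that a generic $f$ avoids the boundaries of any given countable family of open sets.

Consider a dominated splitting $E\oplus E^c\oplus F$ with $\dim E^c=1$. Put $D_n(x)=\|Df^n|_{E^c(x)}\|$ and $D=D_1$. In an adapted metric \cite{G1} there is $\lambda<1$ with $\|Df|_E\|\le\lambda D$ and $D\le\lambda\,m(Df|_F)$, where $m$ is the mininorm. Unless specified, exponents are taken along $E^c$.

For $a>0$, call $x$ {\it $a$-expanded} if $D_n(f^{-n}x)\ge e^{an}$ for all $n\ge1$. Such a point has an unstable disc of uniform size tangent to $E^c\oplus F$. If $D_n(x)\le e^{an}$ for all $n$, then $x$ has a stable disc of uniform size, tangent to $E$ when $a<|\log\lambda|$ and to $E\oplus E^c$ when $a<0$. Pliss's lemma provides such points. Where $F$ is expanded, $W^{uu}$ denotes the leaves tangent to $F$.

\begin{Proposition}\label{Tools}
\begin{enumerate}
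\item {\rm(\cite{Ga,C})} Let $\mu$ be an invariant measure with $F$ uniformly expanded on its support. If $\mu$ is ergodic with negative exponent, then $W^{uu}(\supp\mu)$ crosses transversely the stable manifold of a periodic point in its class. If $E$ is uniformly contracted on $\supp\mu$, then almost every $a$-expanded point is a limit of $a/2$-expanded periodic points of its class, with orbits arbitrarily near $\supp\mu$.
\item {\rm(Liao, see \cite{LW})} Let $0<a<|\log\lambda|/4$. Suppose that $E^c$ is not uniformly expanded on a compact invariant set $\Lambda$, but every compact invariant subset contains an $a$-expanded point. Then some point of $\Lambda$ is a limit of $a/2$-expanded periodic points of index $\dim E$ with stable manifolds of uniform size.
\item {\rm(\cite{G2})} A small isotopy of the derivative along a periodic orbit is realized by a small perturbation near the orbit. It can preserve given compact pieces, disjoint from the orbit, of those strong invariant manifolds that exist throughout the isotopy.
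\item {\rm(\cite{BDK})} Suppose that two saddles with consecutive indices form a heterodimensional cycle, and one has a nontrivial homoclinic class. Then a small perturbation puts them robustly in one chain class.
\end{enumerate}
\end{Proposition}

The following proposition is the core of the paper. It is proved in Section 6, by induction on $\dim E$.

\begin{Proposition}\label{Key}
Let $f$ be generic and far away from tangencies. Write the splitting of $H=H(p)$ as $E\oplus E^c\oplus F$ with $E^c=E_j$. Let $O$ be an open set meeting $W^u(p)$, such that $F$ is uniformly expanded on the maximal invariant set of $H\setminus O$. If $E^c$ is not uniformly expanded on a compact invariant set $\Lambda\subset H\setminus O$, then $W^{uu}(\Lambda)$ meets $O$.
\end{Proposition}

\begin{Lemma}\label{Lead}
Let $f$ and $H$ be as above.
\begin{enumerate}
\item Assume Proposition \ref{Key} for $E_1,\dots,E_{j-1}$, and let $\chi>0$. Then the support of every ergodic measure near enough to $H$, with $E_j$-exponent at least $\chi$, leads to $p$.
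\item Assume it for $E_1,\dots,E_k$, and that $H$ has a periodic point of index $\dim E^s+k$. Then every chain class near enough to $H$ leads to $p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let ergodic measures $\mu_n$, as in the statement or carried by the nearby classes, have supports converging to $\Lambda\subset H$. It suffices to find a stable disc of a point of $H$ that is crossed by unstable discs of $\supp\mu_n$ for large $n$.

Let $l$ be the largest integer such that $E_l$ is not uniformly expanded on $\Lambda$, with $l=0$ if there is none. The leaves tangent to $E_{l+1}\oplus\dots\oplus E^u$ through $\supp\mu_n$ converge to those through $\Lambda$. We are done if $l=0$, or if $\Lambda$ carries a negative $E_l$-exponent. So assume that its least $E_l$-exponent is $0$.

Suppose that $l<j$, or that we are in item 2, and take $E^c=E_l$. Some periodic point of $H$ has exponent less than $-a$, with $0<a<|\log\lambda|$. Let $V_m$ be filtrating neighborhoods shrinking to $H$, and put
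$$O_m=\{x\in V_m:\ D_n(x)<e^{-an}\text{ for }1\le n\le m\}.$$
For large $m$, Proposition \ref{Key} applies to $O_m$ and $\Lambda$. Let $x$ be the first point in $O_m$ of an orbit in $W^{uu}(\Lambda)$. Then $D_n(f^{-n}x)\ge e^{-an}$ for all $n$, since the least $n$ violating this would give $f^{-n}x\in O_m$. So the leaf of $x$ contains a disc, nearly tangent to $F$, of size independent of $m$. For large $m$, the point $x$ is close to a point of $H$ with a uniform stable disc tangent to $E\oplus E^c$. The discs cross, and this persists for nearby leaves.

Suppose that $l\ge j$ in item 1. Take $E^c=E_j$, and assume $\chi<|\log\lambda|$. As $\Lambda$ carries a nonpositive exponent, $\mu_n$-typical orbits have gaps between consecutive $\chi/2$-expanded points whose lengths tend to infinity. The points beginning these gaps have uniform unstable discs. They accumulate at some $y\in\Lambda$ with $D_t(y)\le e^{\chi t/2}$ for all $t$, and the stable disc of $y$ is crossed.
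\end{proof}

\begin{Lemma}\label{Index}
Assume Proposition \ref{Key}. Then, for generic $f$ far away from tangencies, $H$ contains a periodic point of index $\dim E^s+k$.
\end{Lemma}

\begin{proof}
Suppose not, so that $k\ge1$, and take $E^c=E_k$. By genericity there is a neighborhood $\mathcal U$ of $f$ in which $E^c$ is never uniformly expanded on $C(p_g)$, and $C(p_g)$ never robustly contains a point of that index. Call a periodic point {\it weak} if its exponent is so small that Proposition \ref{Tools}(3) can change its sign well inside $\mathcal U$. We may take $p$ weak. Write $\sim$ for the homoclinic relation. By Proposition \ref{Tools}(3,4), for $g$ near $f$:

\smallskip
$(*)$ if $q\sim q'\sim p_g$ have different orbits and $q$ is weak, then $W^{uu}(q)$ misses $W^s(q')$.
\smallskip

Take another weak $q\sim p$ with positive central multiplier. Make this multiplier very close to $1$, and pass to a nearby generic map. By $(*)$ and Hayashi's connecting lemma \cite{H}, a fundamental domain of $W^{uu}(q)$ misses the class, hence also a filtrating neighborhood $V$ of it.

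Linearize the return map in a box around $q$, and change it to $(s,z,u)\mapsto(As,h(z),Bu)$. Here $h'$ is close to $1$, and $h$ has an attracting fixed point $0$ between repelling ones $\pm a$, with $a$ tiny compared with the box. Let $O$ be a ball of radius much less than $a$ around a point of $W^u(p)\cap\{z=u=0\}$ with $|s|\gg a$. Take a generic $g$ extremely close to this map. Straighten its local center-stable and center-unstable manifolds, keeping the three fixed points in place.

For a suitable tiny $\theta$, the set $\mathcal C=\{|z|+\theta|s|<a+\theta|u|\}$ contains $O$ and is forward invariant within the box. Its points converge to $0$ or leave $V$ for good. So $\mathcal C$ misses $H(p_g)$. Proposition \ref{Key} and continuity of the leaves give a transverse homoclinic point $y$ of $p_g$ and a point $y'\in W^{uu}(y)\cap O$. The orbit of $y$ and the backward orbit of $y'$ avoid $\mathcal C\cap\{|s|+|u|\le2a\}$. They also avoid the $3b$-balls around $(0,\pm a,0)$, for some small $b>0$.

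Now perturb the $z$-coordinate in $\{|s|+|u|+|z|\le a+b\}$, a region avoided by these orbits. We make the central map have a single fixed point $T_t$ in $[-a-b,a+b]$, weak and repelling, at height $t\in[-a/4,a/4]$. The $C^1$ size of this perturbation is $O(\sup|h'-1|)$, and $T_t\sim p_g$. As $t$ varies, $W^s_{loc}(T_t)$ sweeps across the local leaf of $y'$. So for some $t$ the leaf $W^{uu}(y)$ contains a point of $W^s(T_t)$.

Approximate $y$ by periodic points that follow its orbit and spend most of their time near $p_g$. They are weak. A last small perturbation near the intersection point contradicts $(*)$.
\end{proof}

\section{Perturbations in the central direction}

In this section we describe the perturbations to be used, and apply them to sets with small exponents. From now on $C$ denotes constants depending only on $d$. We need the towers of \cite{BC} with a bound on the return time.

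\begin{Lemma}\label{Tower}
There is $\kappa_0=\kappa_0(d)$ with the following property. Let $Y$ be compact, without periodic points of period at most $4\kappa_0N$. Then there are a compact set $B$ and an open set $U\supset B$ such that $\overline U,\dots,f^N(\overline U)$ are disjoint and every point of $Y$ reaches $B$ within $\kappa_0N$ steps. The set $U$ lies as near as we wish to $\bigcup_{i=0}^{\kappa_0N}f^i(Y)$. It is a finite union of arbitrarily small pieces with disjoint closures.
\end{Lemma}

\begin{proof}
Put $n=(d+1)(N+1)$ and $k=(2d+3)(n+1)$. Cover $Y$ by finitely many compact sets $Y_i$ whose iterates of order at most $k$ in absolute value are disjoint. We build an open set $G$, with $\overline G,\dots,f^n(\overline G)$ disjoint, that is reached from $Y_1,\dots,Y_i$ within $k$ steps.

To treat $Y_{i+1}$, enlarge $G$ slightly so that, by general position, each orbit segment of length $k$ from $Y_{i+1}$ meets $\partial G$ at most $d$ times. If the segment misses $G$, there is $0\le l\le d$ such that it misses $\overline G$ at all times within $n$ of $(2l+1)(n+1)$. Add to $G$ a small neighborhood of its point at that time. Finitely many additions suffice, and they preserve disjointness.

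Finally, cover $\overline G$ by $d+1$ families of small open sets, each family having disjoint closures. Move the $l$-th family by $f^{l(N+1)}$.
\end{proof}

Let $\Lambda$ be a compact invariant set with a splitting $E\oplus E^c\oplus F$. Extend the splitting to the maximal invariant set of a neighborhood, then continuously to the neighborhood. Around each piece of a tower near $\Lambda$ take a chart $x=(s,z,u)$ adapted to the splitting, and divide $s$ and $u$ by a large number $\beta$. We call the $z$-direction {\it vertical} and use the norm $\max(|s|,|z|,|u|)$.

Having fixed $N$ and $\beta$, we take $\xi>0$ very small. We then take the neighborhood and the pieces so small that, for $k\le CN$, the derivative of $f^k$ between charts is
\begin{equation}\label{diag}
{\rm diag}(A_k,\pm D_k,B_k)+O(\xi),\qquad \|A_k\|\le\lambda^kD_k\le\lambda^{2k}m(B_k).
\end{equation}
Relative errors that tend to $0$ with $\xi$ are called {\it negligible}.

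\begin{Lemma}\label{Real}
Let $w$ be smooth, uniformly small and compactly supported in $U$, and put $h(s,z,u)=(s,z+w,u)$. Suppose that $C_1^{-1}\le1+\partial_zw\le C_1$ and $\|dw\|\le C_2$. Let $N$ be large in terms of $\varepsilon$ and $C_1$, and $\beta$ large in terms of $N$ and $C_2$. Then there is $g_w$, $\varepsilon$-close to $f$ and equal to $f$ outside $\bigcup_{k<N}f^k(U)$, with $g_w^N=f^N\circ h$ on $U$.

Up to a negligible error, its central derivative through the tower is $D_N\cdot(1+dw(v))$. Here the central vector $v$ has vertical component $1$ and other components $O(1/\beta)$.
\end{Lemma}

\begin{proof}
Put $h_k=(s,z+kw/N,u)$ and $g_w=f^{k+1}h_{k+1}h_k^{-1}f^{-k}$ on $f^k(U)$. The map $h_{k+1}h_k^{-1}$ moves points vertically. Its displacement has vertical derivative at most $C_1^2/N$, and its other derivatives, in the Riemannian metric, tend to $0$ as $\beta\to\infty$. Conjugation by $f^k$ preserves the first bound and multiplies the others by constants depending on $N$. For the last assertion, measure central vectors by their $E^c$-component.
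\end{proof}

These estimates are unaffected by a conformal change of metric that keeps $D$ within fixed bounds.

\begin{Proposition}\label{Fit}
Given $\varepsilon>0$ there are $\chi_1>0$ and $n_1$, locally uniform in $f$, with the following property. Suppose that $\Lambda$ has no periodic point of period at most $n_1$, and that its exponents lie in $[-\chi_1,\chi_1]$. Then every neighborhood of $\Lambda$ contains a neighborhood $V$, and supports $\varepsilon$-perturbations $g$ that are arbitrarily $C^0$ small, such that no map close to $g$ has an ergodic measure in $V$ with zero exponent.
\end{Proposition}

\begin{proof}
Take a tower for a small neighborhood $\overline V$ of $\Lambda$. If $\chi_1$ is small, a conformal change of metric gives $1/2\le D_k\le2$ for $k\le\kappa_0N+1$. Rescale the charts so that the unit length is extremely small. Choose a maximal $1$-separated set of points $(s_i,z_i,u_i)$ in $B$ and numbers $t_i\in[z_i+10,z_i+11]$. Put
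$$\Phi(x)=\max\Big(z,\ \max_i\big[t_i-|u-u_i|-L(\zeta_i(s)-z)_+\big]\Big),$$
where $\zeta_i$ is within $1$ of $\zeta_i^0(s)=z_i-5+|s-s_i|$ and $L$ is large. Then $\Phi>z$ near $B$, and the $i$-th term matters only within distance $20$ of its point.

Where $\Phi>z$, the vertical slope is $L$ or $0$. Slope $L$ occurs within $20/L$ of the graph of some $\zeta_i$. Where the slope is $0$, the map $(s,\Phi,u)$ takes values in a sheet
$$\Sigma_i=\{z=t_i-|u-u_i|,\ \ |s-s_i|\le20,\ \ |u-u_i|\le20\}.$$

{\bf Claim.} For some $\vartheta=\vartheta(d)>0$ we can arrange the following. The images of the sheets under $f^k$, $N\le k\le\kappa_0N+1$, stay at vertical distance at least $\vartheta/3$ from the relevant part of each graph $\zeta_l$. The Lipschitz constants of the $\zeta_l$ are bounded in terms of $N$.

\smallskip
Put $m=d+3$ and $b=(2m)^{\kappa_0+2}$, and choose the $t_i$ independently and uniformly. The probability that $m$ given sheets have heights within $10b\vartheta$ of each other over some common $u$ is $O(\vartheta)$. By the Lov\'asz local lemma, for small $\vartheta$ we can avoid this for all $m$-tuples of sheets within distance $100mb$ of each other.

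Fix $l$. The backward orbit of its point passes near the sheets at most $\kappa_0+1$ times in the given range; call these times generations. By (\ref{diag}), near the $l$-th point the image of a sheet is an almost horizontal {\it patch}, lying over a small ellipsoid in the $s$-space. Older ellipsoids are much smaller than younger ones in every direction. Let $e_P\subset\hat e_P$ be the ellipsoids of a patch $P$ corresponding to the radii $21$ and $22$. Let $h_P$ be its height above $\zeta_l^0$, which is constant up to $O(\lambda^N)$. Call $P,P'$ adjacent if $\hat e_P$ meets $\hat e_{P'}$.

A chain of distinct, successively adjacent patches with heights in $[0,(b+1)\vartheta]$ has at most $b$ members. This follows by induction on the number of generations. The runs of older patches between the youngest ones have bounded length. So $m$ patches of the youngest generation would come from a forbidden $m$-tuple.

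Call $P$ {\it low} if $h_P\le0$ or, recursively, if it is adjacent to a low $P'$ and $h_P\le h_{P'}+\vartheta$. By the bound on chains, low patches have $h_P\le b\vartheta$. Take a Lipschitz function $\psi_P\ge0$, equal to $0$ on $e_P$ and to $1$ outside $\hat e_P$. Set
$$\zeta_l=\zeta_l^0+\max\Big(-\vartheta,\ \max_{P\text{ low}}(h_P+\vartheta/2-\psi_P)\Big).$$
This graph passes above the low patches and below the others. The claim follows.

\smallskip
Take $K,L\gg1/\vartheta$. Let $w$ be a fine mollification of $(1-1/K)(\Phi-z)$, and let $g=g_w$. Suppose that an orbit in $V$ passes through, or extremely near, a region of slope $0$. It comes out within $21/K$ of a sheet. By the claim it avoids the steep regions until it meets a region of slope $0$ again, which happens no later than its next visit to $B$. From then on its vertical slopes are at most $1$, and about $1/K$ at visits to $B$.

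Every other orbit in $V$ has slopes at least $1$, and at least $L/2$ at visits to $B$. So no exponent vanishes. The margins in these estimates persist for maps close to $g$.
\end{proof}

\section{Covering the strong unstable leaves}

In this section we construct the perturbation needed for Proposition \ref{Key}. Let $V$ be a small neighborhood of $\Lambda$, let $O$ and $\Omega$ be open sets, and put $Y=\overline V\setminus\Omega$. We assume that all periodic points are hyperbolic. Let $Q$ be the union of the periodic orbits in $Y$ of period at most $4\kappa_0N$. We make three hypotheses.

\smallskip
(H1) Near $Y$, the bundle $F$ is uniformly expanded along orbit segments, and $D\ge e^{-\gamma}$.

(H2) $D>e^{\varepsilon'}$ on $Q$, where $\varepsilon'>0$ is independent of $N$.
\smallskip

Let $\cW(g)$ be the set of $x$ with $\dist(g^{-t}x,Y)\le r_0(2-\theta^t)$ for all $t\ge1$. Here $r_0$ is small and $\theta<1$ is close to $1$. These points have strong unstable leaves. If such a point is slid a short distance along its leaf, its forward iterates lie in $\cW(g)$ for as long as they follow $Y$. Call $x\in\cW(g)$ {\it covered} if some iterate of its leaf meets $O$.

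\smallskip
(H3) If $g$ is $\varepsilon$-close and sufficiently $C^0$ close to $f$, then all points of $\cW(g)$ near $\overline\Omega$ are covered.
\smallskip

The constants are chosen in the following order. First come $\kappa$, a small $\eta$, large $L$, $\omega$, $K$, and a small $\vartheta$, all depending only on $d$. Then come $N$, $\beta$, $\gamma$, $\xi$, the neighborhoods, a large $\ell_0$, a small $\sigma$, and a function $\varphi$. We put $\chi=1/(\kappa N)$.

\medskip
{\bf The tower.} Let $\cN$ be a small convex isolating neighborhood of $Q$. Apply Lemma \ref{Tower} to a neighborhood of $Y$, with $\cN$ and small neighborhoods of the other orbits of low period removed. We extend this tower into $\cN$.

Let $b$ be a bump function equal to $1$ on $\cN$, with slightly larger support. Put $\tau(x)=\sum_{k\ge1}\min_{1\le i\le k}b(f^{-i}x)$. On $\cN\setminus W^u_{loc}(Q)$ this function is finite, satisfies $\tau\circ f=\tau+1$, and has local Lipschitz constant at most exponential in $\tau$. Add to $U$ the points that stay in $\cN$ for $3\kappa_0N$ steps in both directions and satisfy
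$$\tau\bmod4N\in(0,0.7)\cup(2N+0.5,2N+1.2).$$
Enlarge $B$ likewise, using a slightly longer stay and slightly smaller closed intervals. We use one chart at each point of $Q$. Now every orbit segment of length $\kappa N$ near $Y$ meets $B$ or $W^u_{loc}(Q)$.

Define $c(x)=\xi\dist(x,\partial U)$ on the original pieces, and $c(x)=\min(\xi\dist(x,\partial U),c_0e^{-a\tau(x)})$ on the added ones. Here $a$ is large in terms of the bounds on $Df^{\pm1}$, and $c_0$ is small. Then $c$ is $\xi$-Lipschitz, and equals $c_0e^{-a\tau}$ on the added part of $B$. We require $\sigma\le c$ on $B$, except where $\tau>\ell_0$.

Let $\varphi\le\sigma$ be a positive $\xi$-Lipschitz function on $M$ such that, up to a negligible error,
\begin{equation}\label{low}
\varphi(x)D(x)/\varphi(fx)\ge\min(D(x),e^\chi).
\end{equation}
The radii of {\it level} $n$ are
$$\rho_n=\max(2^{-n}\sigma,\varphi),\qquad \varrho_n=\min(c,\rho_n).$$
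The last level is the first $n$ with $\rho_n=\varphi$.

Call $g=g_w$ {\it admissible} if $|w|\le4\varrho_0$, $1+\partial_zw\ge K^{-2}/2$ and $\|dw\|\le4L$. For such $g$, the leaves through $\cW(g)$ are locally graphs over $u$ of slope at most $C/N$. Indeed, $f$ contracts slopes by $\lambda$, and $k$ steps in a tower add at most $CLk\lambda^k/N$.

\medskip
{\bf Labels.} We shall successively create {\it labels} $i$. Each has a center $x_i$, a radius $R_i$, a pair $(t_i,u_i)$, and a growing compact set $P_i$ in the $(s,z)$-space. It imposes the constraint
\begin{equation}\label{con}
|z+w-t_i|\le R_i/K\quad\text{within distance }R_i/(5KL)\text{ of }P_i\times\{u_i\}.
\end{equation}
A {\it cube} is a ball in a chart. The {\it slab} of thickness $h$ centered at $(s_*,z_*,u_*)$ is
$$\{|s-s_*|\le4\omega Kh,\ \ |z-z_*|\le h,\ \ u=u_*\}.$$
A cube is {\it sure} if all its points in $\cW(g)$ are covered, for every admissible $g$ satisfying the constraints imposed so far. A slab is sure if its image under $f^N$ has this property. What is sure remains sure.

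For $a=(s,z)$ and $a'=(s',z')$ put $d_0(a,a')=L(|s-s'|+z-z')_+$. This satisfies the triangle inequality. Write $a\preceq a'$ when it vanishes. The sets $P_i$ will stay {\it compatible}:
\begin{equation}\label{comp}
t_i-t_k\le|u_i-u_k|+d_0(a,a')\qquad(a\in P_i,\ a'\in P_k).
\end{equation}
In each chart define
\begin{align*}
\Phi^-(a,u)&=\max_{i,\ b\in P_i}\big(t_i-|u-u_i|-d_0(b,a)\big),\\
\Phi^+(a,u)&=\min_{i,\ b\in P_i}\big(t_i+|u-u_i|+d_0(a,b)\big),
\end{align*}
and put $\Phi=\med(\Phi^-,z,\Phi^+)$ and $w^0=\Phi-z$. By (\ref{comp}), $\Phi^-\le\Phi^+$, and $\Phi=t_i$ on $P_i\times\{u_i\}$. The function $\Phi$ is nondecreasing for $\preceq$ and $1$-Lipschitz in $u$. On vertical lines, $\Phi^\pm$ are piecewise affine with slopes $0$ and $L$.

\medskip
{\bf The procedure.} We run through the levels in order, enlarging an open set $Z$, the {\it zone}, which is initially empty. At level $n$, call $x\in U$ {\it ready} if $R=\varrho_n(x)\ge K^{-2}\min\varphi$ and there is a sure slab of thickness $R/K$ centered within $R$ of $x$. While there is a ready point $x_j=(s_j,z_j,u_j')$ outside $Z$, we create a label $j$. Its radius is $R_j=R$, and $(t_j,u_j)$ are the last two coordinates of the center of the slab. We then do three things.

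(i) For $a$ in the box $\{|s-s_j|\le\omega R,\ |z-z_j|\le R\}$ put
$$m_j(a)=\med\big(\Phi^-(a,u_j),\,t_j,\,\Phi^+(a,u_j)\big).$$
Put $a$ in $P_j$ if $m_j(a)=t_j$. Add $a$ to an older $P_i$ {\it from above} if $m_j(a)=t_i+|u_i-u_j|\le t_j$ and $a\preceq b$ for some $b\in P_i$. Add it {\it from below} if $m_j(a)=t_i-|u_i-u_j|\ge t_j$ and $b\preceq a$ for some $b\in P_i$. Almost everywhere in the rest of the box, $\partial_zm_j=L$.

(ii) Update $\Phi$. Add $a=(s,z)$ to $P_i$ whenever $\Phi(a,u_i)=t_i$ and, for some $b\in P_i$, either $b\preceq a$ and $z\le t_i$, or $a\preceq b$ and $z\ge t_i$. This preserves (\ref{comp}) and does not change $\Phi$. Afterwards, wherever $w^0\ne0$ and $\partial_z\Phi=0$, we have $a\in P_i$ for some $i$ with $|u-u_i|+|w^0|=|t_i-z|$. Indeed, a term that realizes $\Phi^\pm$ at $(a,u)$ also realizes it at $(a,u_i)$.

(iii) Let $T_j$ be $m_j-z$ truncated to $[-10R,10R]$. Put
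$$e_j=\max\big(|s-s_j|/\omega,\,|z-z_j|,\,|u-u_j'|\big),\qquad G_j=(T_j+20R-60e_j)_+.$$
Add $Z_j=\{G_j>0\}$ to $Z$. It lies between $\{e_j<R/6\}$ and $\{e_j<R/2\}$.

The centers of one level are uniformly separated in a compact set. So each level ends, and then all its ready points lie in $Z$. Since the $\varrho_n$ decrease and are $\xi$-Lipschitz, a later label has at most twice the radius of any earlier label near it.

\begin{Lemma}\label{Geo}
Step (i) preserves compatibility. Every $(s,z)\in P_i$ satisfies $|z-t_i|\le4R_i$ and $|s-s_i|\le2\omega R_i$. A step of level $n$ raises $\Phi^-$ at most to $\max(\Phi^-,z+3\varrho_n)$, and symmetrically for $\Phi^+$.
\end{Lemma}

\begin{proof}
Points of $P_j$ are compatible with the old points by definition. Let $a$ be added to $P_i$ from above, through $b$. Then $t_i+|u_i-u_j|=\Phi^+(a,u_j)$, which gives (\ref{comp}) for every old $a'$. The inequality with the roles exchanged follows from that for $b$, as $d_0(a',b)\le d_0(a',a)$. Additions from below are symmetric.

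Now let both $a\in P_i$ and $a'\in P_k$ be new. If $a$ came from below or $a'$ from above, replace it by the corresponding $b$; this does not increase $d_0(a,a')$. Otherwise $t_i\le t_j\le t_k$. This proves compatibility.

Follow a sequence of additions to $P_i$, each made through the preceding point, and write $H(a)=|z(a)-t_i|$. If the height of $a$ lies between that of $b$ and $t_i$, then $|s(a)-s(b)|\le H(b)-H(a)$. Otherwise call the addition exceptional. It occurs in step (i) of some label $j$, and
$$H(a)+|u_i-u_j|\le2R_j,\qquad|s(a)-s(b)|\le H(b)-H(a)+4R_j.$$
Exceptional additions in one sequence belong to distinct labels.

We claim that the sum of their radii, from any one $j$ on, is at most $CR_j$, with $C$ independent of $\omega$. Argue by induction on the length. For $\omega$ large, the claim for shorter sequences keeps all points after the $j$-th addition within $\omega R_j$ of each other. So later radii are at most $2R_j$. The centers with radii in one dyadic interval $[r,2r)$ then lie in a box with sides $C\omega r,Cr,Cr$. By (iii) there are at most $C$ of them. Summing over $r$ proves the claim, and the bounds on $P_i$ follow.

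Finally, an addition from below does not change $\Phi^-$, and every other new point has $t_i\le z+2R_j$. Its term is at most $z+2R_j$, and exceeds $z$ only within $CR_j$ of it.
\end{proof}

It follows that every cube contained in
$$N_i=\{\dist((s,z),P_i)\le R_i/(10KL),\ \ |u-u_i|\le20R_i\}$$
is sure. Indeed, slide a point along its leaf to $u=u_i$. By (\ref{con}), the map $h$ sends the new point into the slab of the label $i$.

When all levels are finished, let $w$ be a very fine mollification of
$$w^1=(1-K^{-2})w^0+\vartheta\max_jG_j,$$
and put $g=g_w$. We say that $g$ {\it gains} at $x$ if $dw(v)\ge\vartheta$ there.

\begin{Lemma}\label{Gain}
The map $g$ is admissible and satisfies (\ref{con}). At every uncovered $x\in\cW(g)\cap U$ we have $dw(v)\ge0$. Moreover $g$ gains at such an $x$ if the cube of radius $\varphi(x)/4$ around $x$ lies in $Z$, or if $|w(x)|\ge\eta\varphi(x)$.
\end{Lemma}

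\begin{proof}
Admissibility follows from Lemma \ref{Geo}. On the set in (\ref{con}) we have $|\Phi-t_i|\le3R_i/(5K)$ and $|w^0|\le5R_i$. The earlier $G_j$ vanish at $x_i$, so they are at most $CL\omega R_i$ on this set. The later ones are at most $60R_i$. This gives (\ref{con}) for small $\vartheta$.

Near an uncovered point, the regions where $\Phi$ or $m_j$ has slope $0$ are absent, since they lie well inside $\bigcup N_i$. There $dw^1(v)\ge L/2$ almost everywhere on $\{w^0\ne0\}$. On $\{w^0=0\}\cap Z$, consider the largest $G_j$. Its $T_j$ is not truncated, since $|m_j-z|\ge10R_j$ would force $w^0\ne0$. So $dG_j(v)\ge L-62\ge1$. Elsewhere $w^1=0$. Mollification averages these bounds.
\end{proof}

Put $K_1=C\log K$, with $C$ large. Call $y\in U$ {\it $r$-porous at level $m$} if $r\le40\varrho_m(y)$ and, by the end of level $m$, there is a sure cube of radius $r/K_1$ centered on the vertical line of $y$, within $2\eta r$ of $y$.

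\begin{Lemma}\label{Por}
A point of a set $Z_j$ created at level $n$ is $r$-porous at some level $m\le n$, with $r\ge R_j$. A point $y$ with $|w(y)|\ge\eta\varphi(y)$ is $r$-porous at some level, with $r\ge|w(y)|/2$.
\end{Lemma}

\begin{proof}
In the second assertion, either $|w^0(y)|\ge|w(y)|/2$ or the first assertion applies. We work on the vertical line over $(s(y),u_j)$ in the first case, and over $(s(y),u(y))$ in the second. Let $r_1$ be the largest $r$ such that the final $|w^0|$ is at least $r$ somewhere within $\eta r$ of the height of $y$.

If $y\in Z_j$ and $r_1<20R_j$, put $r=20R_j$ and $m=n$. Then $|m_j-z|\le r$ on a segment of length $\eta r$ at the height of $y$.

Otherwise put $r=r_1$, and suppose for instance that $w^0\ge r$ at the point in question. On the segment of length $\eta r$ above it we have $r/2\le\Phi^--z\le2r$. Let $m$ be the first level with $\varrho_m(y)\le r/10$, or the last level if there is none. By Lemma \ref{Geo}, $\Phi^-$ has its final values on the segment by the end of level $m$. In the first case, $m\le n$.

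Either way we have a monotone function of variation at most $Cr$ on the segment. Its slope is $L$ except at points of the sets $P_i$. So these points fill half of the segment, and their labels have $R_i\ge r/C$. If one label has $R_i\ge100KLr$, then $N_i$ contains the required cube.

If not, Lemma \ref{Geo} and (iii) show that there are at most $C\log K$ labels. So some $P_i$ contains two points of the segment at distance at least $r/(C\log K)$. By (ii) it contains everything between them for $\preceq$. Again $N_i$ contains the cube.
\end{proof}

\section{Backward invariance of the zone}

In this section we show that the zone spreads backward along orbits. A {\it passage} is a visit to $U$, and the {\it kick} at a passage $x$ of a $g$-orbit is $|w(x)|$. An $f$-orbit is regarded as having zero kicks. Jumps that are arbitrarily small for the fixed $g$ may be ignored.

\begin{Lemma}\label{Back}
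Consider an orbit segment near $Y$ whose last point is $r$-porous, or lies in $\overline\Omega$, in which case we put $r=\sigma$. Assume one of the following.

{\rm(I)} We have $r\ge\eta\varphi/2$, the earlier kicks are at most $\eta\varphi$, and along the segment
\begin{equation}\label{up}
\varphi(x)D(x)/\varphi(fx)\le e^{2\chi}.
\end{equation}
The stays in $\cN$ have bounded length, and $\varphi$ is a sufficiently small multiple of a fixed function.

{\rm(II)} The earlier kicks and $\varphi$ are sufficiently small in terms of $r$ and the length of the segment.

Then each earlier visit $x$ to $B\setminus\cN$ is the center of a cube of radius $\rho_n(x)/2$ that lies in $Z$ at the end of some level $n$. In case {\rm(II)}, if $x$ is $t$ steps from the end, then
\begin{equation}\label{grow}
\rho_n(x)\ge c_1r\,D_t(x)^{c_1-1}e^{-\gamma t},
\end{equation}
where $c_1>0$ depends on $N$ but not on $\gamma$.
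\end{Lemma}

\begin{proof}
We go backward through the passages. We carry a cube of radius $h$, sure by the end of level $m$, centered on the vertical line of the orbit at distance $e$. If the segment ends in $\overline\Omega$, we begin at the preceding passage with a slab given by (H3), and $m=e=0$.

Let $y$ be the preceding passage, and $D_*$ the central derivative in between. By (\ref{diag}), the cube pulls back to a sure slab at $y$ of thickness $h/D_*$, up to a negligible error. The distance $e$ becomes at most $2e/D_*$ plus the kick. Here we use that $|w|\le4\xi\dist(\cdot,\partial U)$: near the orbit, the perturbation is negligible except at its passages. Call the new values $h$ and $e$ again. There are three cases.

\smallskip
{\it Reset: $c(y)\ge\min(\rho_m,Kh/2)$.} Take the first $n\ge m$ with $\rho_n(y)\le Kh/2$. We check below that $n$ exists and that $e\le\rho_n/4$. Then all points within $\rho_n/2$ of $y$ are ready, hence in $Z$. Lemma \ref{Por} at $y$ supplies a new cube, with $r\ge\rho_n/2$.

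{\it Skip: not a reset, and $c(y)\le h/100$.} Sliding along leaves shows that the cube of radius $(1-C/N)h-5c(y)$ at the height of the slab is sure.

{\it The remaining case.} The point of the vertical line at the height of the slab is ready at level $m$. Lemma \ref{Por} at this point supplies a cube of radius at least $h/(200K_1)$, at a level $m'\le m$. The distance $e$ grows by at most $80\eta\rho_{m'}$.
\smallskip

Every visit to $B$ is a reset, except possibly where $\tau>\ell_0$. Away from such visits, at most $C$ passages separate two resets. Let $r$ be the size supplied by the last reset, and $D_*$ the derivative since then. Using (\ref{low}) we get
$$h\ge r/(AD_*),\qquad e\le Ah,\qquad e\le C\eta\rho_m,$$
where $A=(C\log K)^C$ and the last constant is independent of $\eta$. We take $\eta$ small and $K\gg A^2$. Then $\varphi\le Kh/2$, by (\ref{up}) in case (I) and by assumption in case (II). So $n$ exists, and
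$$\rho_n\ge\min(\rho_m,Kh/4)\ge4e.$$
In case (II), the radius $R'$ at a reset and the radius $R$ at the reset treated just before satisfy $R'D_*/R\ge\min(D_*,2)$. Inside $\cN$, in both cases, this ratio is at least $e^{1/(2\kappa)}$, by (H2) and (\ref{low}).

\smallskip
{\it Long stays.} Suppose that we reach a stay in $\cN$ with $\tau=\ell>\ell_0$. Replace the orbit during the stay by an $f$-orbit that shadows it. By (\ref{low}), the error at the entrance is at most $C\eta\varphi$ in case (I), and it is as small as we wish in case (II). Push forward a disc tangent to $E^c\oplus F$ from the entrance. Its image meets the inner half of our cube. Take a point of the intersection, and follow its backward $f$-orbit instead, with $e=0$.

Along this orbit we skip as long as $c_0e^{-a\tau}\le h/100$. The ratios $c/h$ are bounded by a geometric sequence, so these skips lose at most a factor $C(1+C/N)^{\ell/N}$. They end while $\tau$ is still at least $c_2\ell$, where $c_2>0$ depends only on $a$ and $\varepsilon'$, because $h$ decreases at the rate $\varepsilon'$.

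After that, $c_0e^{-a\tau}$ increases by a factor at least $e^{aN}$ from one passage to the next. So, two passages later, every visit to $B$ is a reset. In case (I) the bound on $\varphi$ still holds: it matters only when $h$ is comparable to $\varphi$, and then the two orbits are extremely close.

These resets give a factor at least $\exp(c_2\ell/(CN))$. The distance between the two orbits is divided by the central derivative, up to a constant and a negligible exponential factor. So the ratio of the radius to this distance improves by a factor exponential in $\ell$. For $\ell_0$ large, the cube of the last reset contains the point of the original orbit, and we continue from there.

Finally, a gap of length $t'$ between resets, ordinary or containing a long stay, has $\log(R'D_*/R)\ge c_1\log D_*-\gamma t'$. Summing gives (\ref{grow}).
\end{proof}

Call an open set a {\it seed} if a neighborhood of its closure lies in $Z$ at a fixed level, for every sufficiently small $\varphi$. Say that $x'$ {\it reaches} $\Omega$ if its orbit stays in $V$ until it enters $\Omega$. We take $\gamma<c_1\chi/4$.

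\begin{Lemma}\label{Seed}
Let $\nu$ be an ergodic measure of $f$ on $Y$, not carried by $Q$, and let $x\in\supp\nu$. Suppose that some point $x'$ reaches $\Omega$, where either $x'\in W^{uu}_{loc}(x)$, or $x$ is $\chi/2$-expanded and $x'$ lies in its unstable disc. Then some seed meets $\supp\nu$.

If $q\in Q$ has index $\dim E$ and a point of $W^u_{loc}(q)$ reaches $\Omega$, then every orbit in $W^s_{loc}(q)\setminus Q$ meets a seed.
\end{Lemma}

\begin{proof}
Apply case (II) to longer and longer backward segments of the orbit of $x'$. At time $-t$, its distance to the orbit of $x$ is at most $\lambda^te^{o(t)}/D_t$ under the first hypothesis. Under the second it is at most $e^{o(t)}/D_t$, and $D_t\ge e^{\chi t/2}$. By (\ref{grow}), the cubes eventually contain the iterate of $x$, unless the backward orbit of $x$ ends in $\cN$.

In that case replace $x$ by nearby $\nu$-typical points, and $x'$ by nearby points on discs through them, as in the treatment of long stays. Their stays in $\cN$ are finite and arbitrarily long, while the ratio of radius to distance at the exit stays bounded below. So the estimate for long stays applies. It applies also to a point of $W^s_{loc}(q)$, since the iterates of a transverse disc through it converge to $W^u_{loc}(q)$.
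\end{proof}

Call an uncovered $g$-orbit segment {\it good} if $g$ gains at all its visits to $B\setminus\cN$. Any $\kappa N$ consecutive steps then contain a gain or a point of $\cN$. So, by (H1), (H2) and Lemma \ref{Gain}, long good segments have average central expansion at least some $c_3>0$, independent of the small $\gamma$. So do good segments of any length that end with a gain. We take $\gamma<c_3/10$.

\section{The proof of Theorem \ref{T1} and Theorem \ref{T2}}

We first prove Proposition \ref{Key}. The following lemma is standard in ergodic optimization.

\begin{Lemma}\label{Sub}
Let $\psi:M\to[-\infty,\infty)$ be upper semicontinuous, with negative integral for every invariant measure. Let $\psi_0\ge\psi$ be continuous. Then there are continuous functions $\psi_1$ and $v$ with $\psi\le\psi_1\le\psi_0$ and $v=\max(0,\psi_1+v\circ f)$.
\end{Lemma}

\begin{proof}
Approximate $\psi$ from above. By compactness of the set of measures, some such $\psi_1$ has negative integrals. Its long Birkhoff sums are then negative. Let $v$ be the maximum of all its Birkhoff sums, including the empty one.
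\end{proof}

Let $\Gamma$ be an open set charged by every invariant measure that has exponent at least $\chi$ or is not supported in $\overline V$. Apply the lemma with $\psi_0=\log D-\chi$, and with $\psi$ equal to $\psi_0$ outside $\Gamma$ and to $-\infty$ on $\Gamma$. After smoothing, $\varphi=\delta e^{-v}$ satisfies (\ref{low}), and satisfies (\ref{up}) outside $\Gamma$. We say that it is {\it adapted to} $\Gamma$. The constant $\delta$ is always chosen last.

\medskip
{\noindent\it Proof of Proposition \ref{Key}.} We may restrict $O$ to a countable family. For $g$ near $f$ we consider two compact invariant sets $J(g)$. Each is a union of orbits all of whose strong unstable leaves miss $O$.

(A) The orbits lie in $X$ and lead to $p_g$. Here $X$ is a compact set, from a countable basis of neighborhoods, whose maximal invariant set has $E$ uniformly contracted and $F$ uniformly expanded. In this case $O$ is any open set meeting $W^u(p)$.

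(B) The orbits lie in $C(p_g)\setminus O$.

We show, first for (A) and then for (B), that generically $E^c$ is uniformly expanded on $J(f)$. For (B) this is the proposition. By Propositions \ref{Gen}(1) and \ref{Tools}(1) and the $\lambda$-lemma, $J(f)$ carries no negative exponent. By genericity, it therefore suffices to find, within $3\varepsilon$ of $f$, an open set of maps $g$ such that $J(g)$ carries no ergodic measure with zero exponent.

Within a small $C^1$ neighborhood, local strong unstable leaves vary continuously under $C^0$ convergence of the map, since the cone fields are preserved. So $J(g)$ is upper semicontinuous in this sense, and being covered is a stable property.

\smallskip
{\it Preparation.} Fix $\varepsilon$ and $N$. Consider the orbits of period at most $4\kappa_0N$ with exponent in $(0,2\varepsilon']$, where $\varepsilon'\ll\varepsilon$. Linearize near them, and multiply the central coordinate by $1+3\varepsilon'b$, with $b$ a bump function. This creates no new orbit of low period. Pass to a nearby generic map, and call it $f$ again.

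Take $\Lambda=J(f)$ in case (A), and $\Lambda=H$ in case (B). In case (A), start with $\Omega$ empty. In case (B), let $\Omega$ consist of a large relatively compact part of $O$ and neighborhoods of finitely many covered points. We choose these so that every measure on $\Lambda\setminus\Omega$ has exponent greater than $-\gamma/2$, and every orbit of low period there has exponent greater than $2\varepsilon'$.

Apply Lemma \ref{Sub} with $\psi_0=2\varepsilon'-\log D$. Let $\psi$ be $\psi_0$ on $Q$, $-\gamma/2-\log D$ on the rest of $\Lambda\setminus\Omega$, and $-\infty$ elsewhere. A conformal change of metric replaces $D$ by $De^{v-v\circ f}$, which is at most $\max(D,e^{2\varepsilon'})$. For small $V$, hypotheses (H1)--(H3) now hold. They still hold if we add to $\Omega$ a relatively compact open subset of $\bigcup_nf^{-n}(O)$.

\smallskip
{\it Case (A).} We enlarge $\Omega$ so that a point of $W^u_{loc}(q)$ reaches it, for each $q\in Q$. We claim that it can be further enlarged so that Lemma \ref{Seed} applies to every ergodic measure of exponent at least $\chi$ on $\overline{V_0}\setminus(\Omega\cup Q)$, for some neighborhood $V_0\subset V$ of $\Lambda$.

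Otherwise take an exhausting sequence of enlargements, and counterexamples converging to a measure $\mu$ on $\Lambda$. By Pliss's lemma, their $\chi/2$-expanded points accumulate on a set of positive $\mu$-measure. By Proposition \ref{Tools}(1), infinitely many of them have an unstable disc crossing the local stable manifold of one fixed periodic orbit in $V$ that leads to $p$. Its unstable manifold meets $O$, and the $\lambda$-lemma gives a contradiction.

By Lemma \ref{Seed} and compactness, there is a finite union $S$ of seeds with two properties. First, $Q$ has a neighborhood $\cN'$ such that orbits with tiny kicks that come from outside $\cN$ meet $S$ before $\cN'$. Second,
$$\Gamma=S\cup\cN'\cup\Omega\cup(M\setminus\overline{V_0})$$
is charged by all measures of exponent at least $\chi$. Build $g$ with $\varphi$ adapted to $\Gamma$. Since $\sigma$ is small, $J(g)\subset V_0\setminus\overline\Omega$.

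Call a chain class of $g|_{J(g)}$ {\it active} if it meets $\overline S$ or contains a kick of size at least $\eta\varphi$. From any of its points outside $\cN$, follow a pseudo orbit in the class to the first such point. Lemmas \ref{Por} and \ref{Back}(I) show that its orbit segments are good. So $E^c$ is uniformly expanded on the union of $Q$ and the active classes, which is compact, and hence on a neighborhood of this union.

The space of chain classes is totally disconnected. So the chain recurrent set of $g|_{J(g)}$ splits into two disjoint compact invariant sets: a uniformly expanded one, and a union $\Delta$ of inactive classes disjoint from $Q$. Orbits in $\Delta$ avoid $\Gamma$. By (\ref{up}) and Lemma \ref{Real}, their exponents lie in $[-C/N,C/N]$. They visit $U$, so their periods exceed $N$.

For $N$ large, Proposition \ref{Fit} applies to $g$ and $\Delta$, with support away from the expanded part. By semicontinuity of $J$, it gives the required open set. This settles (A).

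\smallskip
{\it Case (B).} Take $V$ filtrating. By the induction hypothesis and Lemma \ref{Lead}(1), we may assume that every ergodic measure in $\overline V$ with exponent at least $\chi/2$ leads to $p$. Add to $\Omega$ a small ball $O_1\subset V\cap\bigcup_nf^{-n}(O)$ meeting $W^u(p)$.

\smallskip
{\bf Claim 1.} Let $\Delta\subset Y$ be a compact invariant set whose points lead to $p$ and on which $E^c$ is not uniformly expanded. Then $\Delta$ meets a seed.

\smallskip
We may take $\Delta$ minimal with these properties. It is then the support of an ergodic measure $\nu$ with nonpositive exponent. If $E$ is uniformly contracted on $\Delta$, then $W^{uu}(\Delta)$ meets $O_1$ by case (A), and Lemma \ref{Seed} applies.

Otherwise $\Delta$ carries an exponent at least $10\alpha$, where $\alpha=|\log\lambda|/10$. It suffices to find an $\alpha/2$-expanded point $y\in\Delta$ whose unstable disc crosses a stable manifold of a hyperbolic set of index $\dim E$ in its class. The iterates of that disc then meet $O_1$, and Lemma \ref{Seed} applies again.

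If every compact invariant subset of $\Delta$ contains an $\alpha$-expanded point, Proposition \ref{Tools}(2) gives $y$. If not, some subset $\Delta'$ has all its exponents at most $\alpha$. Say that $x$ {\it ends an $\ell$-burst} if $D_n(f^{-n}x)>e^{2\alpha n}$ for $1\le n\le\ell$. For large $\ell$ this happens at some points of $\Delta$, but at no point near $\Delta'$. So a typical orbit has arbitrarily long gaps between such points.

Let $y_\ell$ be a limit of points beginning these gaps. Then $D_n(y_\ell)\le e^{2\alpha n}$ for all $n$, because the first violation would end a new burst. Also $\omega(y_\ell)$ contains no end of a burst. So it is a proper subset of $\Delta$ with exponents at most $2\alpha$, hence hyperbolic of index $\dim E$. The points $y_\ell$ have uniform stable discs, and they accumulate at a $2\alpha$-expanded point $y$. This proves the claim.

\smallskip
Let $Y^*$ be the compact set of points of $Y$ that lead to $p$. By Claim 1 and compactness, there is a finite union $S$ of seeds such that $E^c$ is uniformly expanded on the maximal invariant set of $Y^*\setminus S$. So there are $C_0,c_4>0$ such that fine pseudo orbits of length $t$ near $Y^*\setminus S$ expand $E^c$ by at least $e^{c_4t}/C_0$. Put
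$$\Gamma_T=\{x:\ x,\dots,f^{-T}x\in V,\ \ D_T(f^{-T}x)>e^{\chi T/2}\}.$$

{\bf Claim 2.} If $T$ is large and $\sigma_1$ is small, then every $\sigma_1$-pseudo orbit in $Y\setminus S$ that ends at $p$, or has length at least $T$ and ends in $\Gamma_T$, has the following property. Up to $T$ steps before its end, it stays in a given neighborhood of $Y^*\setminus S$.

\smallskip
Indeed, let $T\to\infty$ and let $\sigma_1\to0$ fast enough. The final segments accumulate on $p$, or on the support of an ergodic measure with exponent at least $\chi/2$, which leads to $p$. So all limits of earlier points lead to $p$.

For $T$ large, a pseudo orbit of the second kind therefore has average expansion at least some $c_5>0$. Build $g$ with $\varphi$ adapted to $\Gamma_T\cup(M\setminus\overline V)$. We have $C(p_g)\subset V$.

Consider a typical orbit of an ergodic measure on $J(g)$. Cut it at the visits to $S$ and at the kicks of size at least $\sigma_2$, where $\sigma_2\ll\sigma_1$. At each cut $g$ gains, and the point is porous with size bounded below independently of $\delta$. Between cuts the orbit is a $\sigma_1$-pseudo orbit of $f$. There are three kinds of stretches between consecutive cuts.

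If the stretch visits $\Gamma_T$ at least $T$ steps after its beginning, split it at the last such visit. The first part expands at rate $c_5$, by Claim 2 and Lemma \ref{Gain}. The second part is good, by Lemma \ref{Back}(I), restarted at every kick larger than $\eta\varphi$. Its stays in $\cN$ are bounded, since longer ones would meet $\Gamma_T$.

If the stretch has no such visit and is longer than $2T$, then it is good after its first $T$ steps, for the same reason. Its average expansion is at least $c_3/2-\gamma$.

If it has length at most $2T$, use constants $\sigma_2\gg\sigma_3\gg\dots\gg\sigma_{2T+3}\gg\delta$, fixed in advance. Go backward with Lemma \ref{Back}(II) until a kick of size at least $\sigma_3$. Restart there and continue until a kick of size at least $\sigma_4$, and so on. This shows that the stretch is good.

So the measure has positive exponent if there are cuts. If there are none, continue a long typical segment by a pseudo orbit in $C(p_g)$, until it reaches a cut, $\overline\Omega$ or $p$. If on the way it meets $\Gamma_T$, or if it reaches $p$, then Claim 2 shows that the segment expands. Otherwise the segment is good after its last visit to $\Gamma_T$, and Claim 2 applies before that visit.

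Hence $E^c$ is uniformly expanded on $J(g)$, which is an open condition. This ends the proof of Proposition \ref{Key}.\qed

\bigskip
{\noindent\it Proof of Theorem \ref{T1}.} By Lemmas \ref{Index} and \ref{Lead}(2), every chain class near $H(p)$ leads to $p$. The same lemmas for $f^{-1}$ show that $p$ leads to it. So it equals $H(p)$.\qed

\bigskip
{\noindent\it Proof of Theorem \ref{T2}.} Let $f$ be generic and far away from tangencies, and let $\varepsilon>0$. By Theorem \ref{T1}, the union of the aperiodic classes is compact. By Proposition \ref{Gen}(2), it splits into finitely many compact invariant sets according to $\dim E^s$, and all its central exponents vanish.

Take a small neighborhood $\Delta$ of this union in ${\rm CR}(f)$ that is open, closed and a union of classes. The rest of ${\rm CR}(f)$ consists of finitely many isolated homoclinic classes $H_1,\dots,H_m$. Apply Proposition \ref{Fit} to the parts of $\Delta$, with support away from the $H_i$, and let $g$ be a generic map very close to the result.

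Every class of $g$ lies near $\Delta$ or near some $H_i$. Near $\Delta$ there is no ergodic measure with zero exponent, hence no aperiodic class. Near $H_i$, the map $g$ agrees with a diffeomorphism very close to $f$, so by Proposition \ref{Gen}(1) its only class there contains a periodic point.

Thus all classes of $g$ are homoclinic. By Theorem \ref{T1} they are isolated, hence finite in number. By Proposition \ref{Gen}(1), the number stays finite in a neighborhood of $g$. As $\varepsilon$ is arbitrary, the theorem follows.\qed

\end{document}
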